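# A Hessian multiplier and the sharp exponent in the Limiting Absorption Principle for step potentials with a Lipschitz interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be constant on each side of an arbitrary Lipschitz graph in $\mathbb R^n$, $n\ge2$. We prove resolvent estimates for $-\Delta+V$ up to the real axis with the exponent $q_n=\frac{2(n+2)}{n-1}$ and arbitrarily weak power weights, and we show that $q_n$ cannot be lowered. We also determine, for all $q\ge2$ and all $n$, the sharp growth exponent of the $L^q$-norms of Dirichlet spectral clusters on Lipschitz domains, with or without penetrable Lipschitz inclusions. Both results come from an inequality that bounds a solution of the Helmholtz equation by its Cauchy data, independently of the shape of the domain. Its proof uses a solution of the $(n-1)$-Hessian equation as a Morawetz multiplier.

## 1. Introduction

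This paper is about the Limiting Absorption Principle (LAP) for the step potential
$$V(x',y)=\begin{cases}V_1&\text{if }y>\gamma(x'),\\ V_2&\text{if }y<\gamma(x'),\end{cases}\qquad x=(x',y)\in\mathbb R^{n-1}\times\mathbb R,\tag{1}$$
where $V_1>V_2$ and $\gamma$ is any Lipschitz function. We write $\mathcal R(z)=(-\Delta+V-z)^{-1}$.

For constant potentials, $L^{q'}$–$L^q$ resolvent estimates hold down to the Stein–Tomas exponent $\frac{2(n+1)}{n-1}$, see [8, 10]. Mandel and Scheider [13] proved that this persists for the flat interface $\gamma=0$ at frequencies $\lambda>V_1$, and they applied it to nonlinear Helmholtz equations. Their proof uses the Fourier transform along the interface. For curved interfaces there are estimates of weighted $L^2$ and Morrey–Campanato type [7, 9, 14]. Those estimates allow a wave to stay forever in a tube of fixed width, so they give no $L^q$-decay.

We show that the critical exponent for general interfaces is
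$$q_n:=\frac{2(n+2)}{n-1}.$$
To separate decay from local regularity we use the norms $\|u\|_{X^q}:=\big\|(\|u\|_{L^2(Q)})_Q\big\|_{\ell^q}$, where $Q$ runs through the unit lattice cubes.

**Theorem 1.** *Let $n\ge2$, let $V$ be given by (1) and let $J\subset(V_2,\infty)\setminus\{V_1\}$ be compact. Then for all $q\ge q_n$ and $\tau>0$*
$$\sup_{\lambda\in J,\ 0<|\varepsilon|\le1}\big\|\langle x\rangle^{-\tau}\mathcal R(\lambda+\mathrm i\varepsilon)\langle x\rangle^{-\tau}\big\|_{X^{q'}\to X^q}<\infty .$$
*If in addition $q<\infty$ and $(n-2)q\le2n$, the same holds from $L^{q'}(\mathbb R^n)$ to $L^q(\mathbb R^n)$. The bounds depend on $\gamma$ only through its Lipschitz constant.*

The exponent is optimal, because a curved ridge of the interface acts as a waveguide.

**Theorem 2.** *For every $n\ge2$ there is a Lipschitz function $\gamma$ with the following property. Let $\lambda>V_2$, $\tau\ge0$ and $1\le p\le2\le q\le\infty$. If the operators $\langle x\rangle^{-\tau}\mathcal R(\lambda+\mathrm i\varepsilon)\langle x\rangle^{-\tau}$, $0<\varepsilon\le1$, are uniformly bounded from $X^p$ to $X^q$ or from $L^p$ to $L^q$, then*
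$$\frac1p-\frac1q\ge\frac{3-6\tau}{n+2}.$$

In Lebesgue spaces Theorem 1 covers $8\le q<\infty$ for $n=2$, $5\le q\le6$ for $n=3$ and $q=4$ for $n=4$. For $n\ge5$ we have $\frac3{n+2}>\frac2n$, so none of the $L^p$–$L^q$ estimates of the flat case extends to all Lipschitz interfaces.

The dual variational method of Evéquoz and Weth [6] gives the following application.

**Corollary 1.** *Let $n=2$, $8\le q<\infty$ or $n=3$, $5\le q<6$. Let $V$ be given by (1) and $V_2<\lambda\ne V_1$. Let $Q\not\equiv0$ be continuous with $0\le Q\lesssim\langle x\rangle^{-a}$ for some $a>0$. Then*
$$-\Delta u+Vu-\lambda u=Q|u|^{q-2}u\quad\text{in }\mathbb R^n$$
*has a nontrivial real solution with $\langle x\rangle^{-\tau}u\in L^q(\mathbb R^n)$ for all $\tau>0$.*

The counterpart of the LAP on bounded domains is the estimate for spectral clusters. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. Let $\Gamma\subset\Omega$ be a compact hypersurface, possibly empty, that is locally a Lipschitz graph, and let $\varrho>0$ be locally constant on $\Omega\setminus\Gamma$. We denote by $\Pi_\mu$ the spectral projection of the Dirichlet operator $-\varrho^{-1}\Delta$ for the interval $[\mu^2,(\mu+1)^2]$.

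**Theorem 3.** *For all $n\ge2$, $\tau>0$ and $\mu\ge1$ we have*
$$\|\Pi_\mu\|_{L^2(\Omega)\to L^q(\Omega)}\lesssim\mu^{\alpha(q)+\tau},\qquad
\alpha(q)=\begin{cases}\frac{2(n-1)}3\big(\frac12-\frac1q\big)&\text{if }2\le q\le q_n,\\[2pt] n\big(\frac12-\frac1q\big)-\frac12&\text{if }q_n\le q\le\infty .\end{cases}$$
*There is a convex domain on which, with $\varrho=1$, the exponent $\alpha(q)$ cannot be lowered for any $q$.*

Sharp cluster bounds are due to Sogge [18] on closed manifolds and to Smith and Sogge [17] on surfaces with smooth boundary. Smooth boundaries in higher dimensions are treated in the recent preprint [22], and polygons in [1]. The exponents $\alpha(q)$ are those proposed by Koch, Smith and Tataru [11] for the related problem of Lipschitz metrics on closed manifolds. They proved them up to logarithms for $n=2$, and for $q>\frac{6n-2}{n-1}$ if $n\ge3$. These results do not cover Lipschitz boundaries or interfaces, since flattening one produces coefficients that are merely measurable.

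The main tool for Theorems 1 and 3 is an inequality of isoperimetric type.

**Theorem 4.** *Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain or one side of a Lipschitz graph. Let $u\in H^2(\Omega)$ vanish outside a ball of radius $R\ge1$. Then for all $\tau>0$*
$$\|1_\Omega u\|_{X^{q_n}}^2\le C_{n,\tau}R^\tau\left(\int_{\partial\Omega}\big(|u|^2+|\nabla u|^2\big)+\int_\Omega|\Delta u+u|\,\big(|u|+|\nabla u|\big)\right).$$
*The constant does not depend on $\Omega$, not even on its Lipschitz character.*

**Remark 1.**

(a) We do not know whether the factors $R^\tau$, $\mu^\tau$ and the weights can be removed. The loss in Theorem 4 comes only from Lemma 3.

(b) By Fatou's theorem, the weighted resolvents in Theorem 1 converge weakly as $\varepsilon\to\pm0$ for almost every $\lambda$. For every $\lambda\in J$ they converge along subsequences. We do not discuss radiation conditions.

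We briefly explain the method. Morawetz estimates test the stress tensor of $u$ against the Hessian of a convex function. In interaction estimates [3] this function depends linearly on $|u|^2$, and Planchon and Vega [15] used such identities on domains. They are quartic in $u$, whereas $q_n<4$ for $n\ge5$. Serre [16] reached smaller exponents for positive semidefinite tensors by testing with a solution of the Monge–Ampère equation. The stress tensor of a wave, however, is indefinite.

We test with a solution of $\sigma_{n-1}(D^2\phi)=F$, where $F$ is a local average of $|\nabla u|^2$. This function need not be convex, but the loss of convexity is paid for by the null Lagrangian $\det D^2\phi$. The indefinite part of the tensor is controlled by differentiating the equation for $\phi$ twice. This last step is modelled on Kolesnikov's Sobolev estimates for optimal transport maps [12].

Section 2 collects the identities for the stress tensor. In Section 3 we state two propositions and deduce Theorem 1 and Corollary 1. Theorems 2, 3 and 4 are proved in Sections 4, 5 and 6, and the propositions in Sections 7 and 8. The logical order is
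$$\text{Proposition 1}\ \Rightarrow\ \text{Theorem 4}\ \Rightarrow\ \text{Proposition 2}\ \Rightarrow\ \text{Theorems 1 and 3}.$$

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $B_r$ for a ball of radius $r$. For symmetric matrices, $M:S=\operatorname{tr}(MS)$ and $|M|^2=M:M$. The spaces $X^q$ increase with $q$, and $X^p\subset L^p$, $L^q\subset X^q$ for $p\le2\le q$. Constants in $\lesssim$ may depend on $\tau$ and on the fixed data.

## 2. The stress tensor

Let $W$ be real and constant on each side of a Lipschitz graph. For $u\in H^2_{\rm loc}$ put
$$f=\Delta u+Wu,\qquad\rho_0=|u|^2,\qquad S_0=\operatorname{Re}(\nabla u\otimes\nabla\bar u).$$
The product rule gives
$$\begin{aligned}\tfrac12\Delta\rho_0&=\operatorname{tr}S_0-W\rho_0+\operatorname{Re}(\bar fu),\\ \operatorname{div}S_0&=\tfrac12\nabla\operatorname{tr}S_0-\tfrac12W\nabla\rho_0+\operatorname{Re}(\bar f\nabla u).\end{aligned}\tag{2}$$
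Hence the stress tensor $S_0-\frac14D^2\rho_0$ satisfies
$$\operatorname{div}S_0-\tfrac14\nabla\Delta\rho_0=\tfrac12\rho_0\nabla W+\operatorname{Re}(\bar f\nabla u)-\tfrac12\nabla\operatorname{Re}(\bar fu).\tag{3}$$

We need the following form of the Morrey–Campanato estimate of Perthame and Vega [14].

**Lemma 1.** *Let $\rho_0\ge0$ be an integrable function and $S_0\ge0$ an integrable matrix field on $\mathbb R^n$. Assume that*

- *(a) $\operatorname{div}S_0-\frac14\nabla\Delta\rho_0$ is a sum of derivatives of order at most two of measures of total mass $\lesssim E$;*
- *(b) $\int_{B_r}\rho_0\lesssim\int_{B_{3r}}\operatorname{tr}S_0+E$ for all concentric balls with $r\ge1$.*

*Then $\int_{B_r}(\rho_0+\operatorname{tr}S_0)\lesssim rE$ for all balls with $r\ge1$.*

*Proof.* Take the centre to be $0$. For $r_0\ge1$ let $N=\sup_{r\ge r_0}r^{-1}\int_{B_r}\rho_0<\infty$. For $r\ge r_0$ we test (a) with $\nabla\psi$, where $\psi=(r^2+|x|^2)^{1/2}$. This function is convex, $D^2\psi\gtrsim r^{-1}I$ on $B_{3r}$, and $|\Delta^2\psi|\lesssim\psi^{-3}$. Therefore
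$$\frac1r\int_{B_{3r}}\operatorname{tr}S_0\lesssim\int\psi^{-3}\rho_0+E\lesssim r_0^{-2}N+E.$$
By (b) we get $N\lesssim r_0^{-2}N+E$. Fixing $r_0$ large proves the claim. $\square$

## 3. Proof of Theorem 1 and Corollary 1

The first proposition is the core of the paper. Functions on the torus $\mathbb T=\mathbb R^n/\ell\mathbb Z^n$ are identified with periodic functions on $\mathbb R^n$.

**Proposition 1.** *For $n\ge2$ there is $\delta=\delta(n)\in(0,\frac12)$ with the following property. Let $\ell\ge1$, let $\rho$ be a smooth function and $S\ge0$ a smooth symmetric matrix field on $\mathbb T$ with $F:=\operatorname{tr}S>0$. Put $Z=\nabla(\rho-F)$ and assume:*

- *(H1) $\|\operatorname{div}S-\frac14\nabla\Delta\rho\|_{L^1(\mathbb T)}\le1$.*
- *(H2) $\int_{B_r}F\le r$ for all balls with $1\le r\le\ell$.*
- *(H3) At every point and for every unit vector $e$, with $s=e\cdot Se$,*
$$(\partial_eF)^2\le F\min\{(4+\delta)s,\ \delta(F-s)\},\qquad(Z\cdot e)^2\le\delta F\min\{s,\ F-s\}.$$

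*Then $\int_{\mathbb T}F^{\frac{n+2}{n-1}}\le C_{n,\tau}\ell^\tau$ for all $\tau>0$.*

The second is the version of Theorem 4 for two media. It contains no boundary terms.

**Proposition 2.** *Let $W$ take the nonzero real values $W_1\ne W_2$ above and below a Lipschitz graph. For $u\in H^2(\mathbb R^n)$ put $f=\Delta u+Wu$ and*
$$E=\int_{\mathbb R^n}|f|\big(|f|+|u|+|\nabla u|\big).$$
*Then $\|1_{B_R}u\|_{X^{q_n}}^2\lesssim R^\tau E$ for all $\tau>0$ and all balls of radius $R\ge1$. The constant depends only on $n$, $\tau$, the Lipschitz constant and, locally uniformly, on $W_1,W_2$.*

**Proof of Theorem 1.** For the first claim we may take $q=q_n$. Let $\|\langle x\rangle^\tau g\|_{X^{q'}}=1$, $u=\mathcal R(\lambda+\mathrm i\varepsilon)g$ and $N=\|\langle x\rangle^{-\tau}u\|_{X^q}$. Then $\|g\|_2\lesssim1$, $u\in H^2$ and $N<\infty$.

The imaginary and real parts of the equation tested with $\bar u$ give $|\varepsilon|\,\|u\|_{H^1}^2\lesssim\int|g||u|$. We apply Proposition 2 with $W=\lambda-V$ and $f=-g-\mathrm i\varepsilon u$. By Caccioppoli's inequality on unit cubes and Hölder's inequality,
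$$E\lesssim\|g\|_2^2+\int|g|(|u|+|\nabla u|)\lesssim1+N.$$
Summing over dyadic radii we get $N\lesssim\sum_{j\ge0}2^{-j\tau}2^{j\tau/2}E^{1/2}\lesssim(1+N)^{1/2}$. Hence $N\lesssim1$.

For the second claim let $R_0=(1-\Delta)^{-1}$ and $U=1+z-V$, so that
$$\mathcal R(z)=R_0+R_0UR_0+R_0U\mathcal R(z)UR_0.$$
Since $H^1\subset L^q$, the first two terms map $L^{q'}$ to $L^q$. Moreover $\|1_QR_01_{Q'}\|_{L^{q'}\to L^2}\lesssim e^{-\operatorname{dist}(Q,Q')/2}$ for unit cubes. So $\langle x\rangle^\tau R_0\langle x\rangle^{-\tau}$ maps $L^{q'}$ to $X^{q'}$, and its adjoint maps $X^q$ to $L^q$. The first claim now bounds the third term. $\square$

**Proof of Corollary 1.** Let $K$ be a weak limit of $\operatorname{Re}\mathcal R(\lambda+\mathrm i\varepsilon_j)$, $\varepsilon_j\to0$, between the weighted Lebesgue spaces of Theorem 1. It is a symmetric right inverse of $L=-\Delta+V-\lambda$, and $KL\varphi=\varphi$ for $\varphi\in C_c^\infty$. The operator $T=Q^{1/q}KQ^{1/q}:L^{q'}\to L^q$ is compact. Indeed, we may take $\tau<a/q$, and $W^{2,q'}$ embeds compactly into $L^q$ on balls.

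Choose a real, rapidly oscillating $\varphi\in C_c^\infty(\{Q>0\})$. Then $v=Q^{-1/q}L\varphi$ satisfies $\int vTv=\int\varphi L\varphi>0$. So $\int vTv$ attains a positive maximum on the real unit ball of $L^{q'}$. A multiple $v$ of the maximizer solves $Tv=|v|^{q'-2}v$, and $u=K(Q^{1/q}v)$ is the required solution. $\square$

## 4. Proof of Theorem 2

Write $x'=(x_1,z)$ with $z\in\mathbb R^{n-2}$. For $R=4^j$, $j\in\mathbb N$, we set
$$\gamma(x')=\sqrt{(R-|z|)^2-(x_1-R)^2}-R\qquad\text{if }|x'-Re_1|\le R/10 .$$
This function is Lipschitz on the union of these balls, and we extend it to $\mathbb R^{n-1}$.

Fix a large $R=4^j$ and put $w=R^{1/3}$. We use the coordinates
$$x_1-R=r\sin\vartheta,\qquad y+R=r\cos\vartheta,\qquad\xi=(r-R,z).$$
Let $c>0$ be small. On $\{|\xi|<cR,\ |\vartheta|<c\}$ the potential depends only on $\xi$, and it equals $V_2$ exactly where $r<R-|z|$.

By continuity we can choose $\nu\ge\frac12$ such that the operator
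$$-\Delta_\xi+U,\qquad U=(\nu^2-\tfrac14)r^{-2}+V-\lambda,$$
has lowest Dirichlet eigenvalue $0$ on $\{|\xi|<cR\}$. Clearly $\nu\lesssim R$. A trial function supported in the ball of radius $w/2$ about $\xi=(-w,0)$ shows that $(\nu^2-\frac14)R^{-2}\ge\lambda-V_2-Cw^{-2}$. For small $c$ this implies
$$U\ge(\lambda-V_2)\Big(\frac{R^2}{r^2}-1\Big)+V-V_2-\frac C{w^2}\ge\frac1{w^2}\Big(c'\frac{|\xi|}w-C\Big)$$
with some $c'>0$. The normalized ground state $\varphi$ satisfies Agmon's identity
$$\int|\nabla(e^{|\xi|/w}\varphi)|^2+(U-w^{-2})e^{2|\xi|/w}\varphi^2=0.$$
Hence $\int e^{2|\xi|/w}(\varphi^2+w^2|\nabla\varphi|^2)\lesssim1$.

Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and define
$$u=\chi(\vartheta/c)\,\chi(|\xi|/cR)\,r^{-1/2}e^{\mathrm i\nu\vartheta}\varphi(\xi),\qquad g=(-\Delta+V-\lambda)u .$$
Only derivatives of the cutoffs contribute to $g$. Those in $\vartheta$ carry the factor $\nu r^{-2}\lesssim R^{-1}$ or a smaller one, and those in $\xi$ are supported where $|\xi|/w\gtrsim R^{2/3}$. Thus $\|e^{|\xi|/2w}g\|_2\lesssim R^{-1}$. Also $\|u\|_{L^2(\{|\xi|\le Cw\})}\gtrsim1$, and this part of the support of $u$ meets $O(Rw^{n-1})=O(w^{n+2})$ unit cubes. Hölder's inequality gives
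$$\|u\|_{X^q}\gtrsim w^{(n+2)(\frac1q-\frac12)},\qquad\|g\|_{X^p}\lesssim w^{-3+(n+2)(\frac1p-\frac12)}.$$
We have $u=\mathcal R(\lambda+\mathrm i\varepsilon)(g-\mathrm i\varepsilon u)$, and $u$ is supported in $\{|x|\le2R\}$. Letting $\varepsilon\to0$, either hypothesis of the theorem yields $\|u\|_{X^q}\lesssim w^{6\tau}\|g\|_{X^p}$. The claim follows as $w\to\infty$. $\square$

## 5. Proof of Theorem 3

Let $u=\Pi_\mu u$ and $\|u\|_2=1$. We extend functions by zero and write $\tilde u(x)=u(x/\mu)$. We first show that
$$\|\tilde u\|_{X^{q_n}}^2\lesssim\mu^{n-1+\tau}.\tag{4}$$

A fixed smooth partition of unity splits $u$ into finitely many functions $w\in H_0^1(\Omega)$ with
$$\mu\|w\|_2+\|\nabla w\|_2+\|(\Delta+\mu^2\varrho)w\|_2\lesssim\mu .$$
We can arrange that each piece is of one of two types. Either $\varrho$ is constant on its support, or it is supported in an interior cylinder where $\Gamma$ is a graph across which $\varrho$ jumps. In the second case Proposition 2 applies to $\tilde w$ with $E\lesssim\mu^{n-1}$ and $R\sim\mu$.

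In the first case let $\varrho_0$ be the constant value. By [20, Theorem 1.12] there are smooth domains $\Omega_j\uparrow\Omega$, with outer normals $\nu_j$, and a smooth vector field $Y$ with $Y\cdot\nu_j\ge c>0$. Let $w_j\in H^2\cap H_0^1(\Omega_j)$ solve $\Delta w_j=\Delta w$. This is the orthogonal projection of $w$ onto $H^1_0(\Omega_j)$, so $w_j\to w$ in $H^1$. For large $j$, Rellich's identity with the multiplier $Y\cdot\nabla\bar w_j$ gives
$$\int_{\partial\Omega_j}|\nabla w_j|^2\lesssim\|\nabla w_j\|_2^2+\mu^2\|w_j\|_2^2+\|(\Delta+\mu^2\varrho_0)w_j\|_{L^2(\Omega_j)}\|\nabla w_j\|_2\lesssim\mu^2 .$$
We rescale by $\mu\sqrt{\varrho_0}$, apply Theorem 4 and let $j\to\infty$. This proves (4).

Next write $u=(1-\mu^{-2}\varrho^{-1}\Delta)^{-n}u_1$, where $u_1=\Pi_\mu u_1$ and $\|u_1\|_2\lesssim1$. By the maximum principle,
$$|\tilde u|\lesssim(\min\varrho-\Delta)^{-n}|\tilde u_1|\quad\text{on }\mathbb R^n.\tag{5}$$
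The kernel of this operator is bounded and decays exponentially. So $\|\tilde u\|_q\lesssim\|\tilde u_1\|_{X^{q_n}}$ for $q\ge q_n$, and (4) applied to $u_1$ proves the estimate in this range. Interpolation with $q=2$ gives the remaining range.

We turn to optimality. By Weyl's law, infinitely many $\Pi_\mu$, $\mu\in\mathbb N$, have rank $\gtrsim\mu^{n-1}$. For these, (5) gives
$$\mu^{\frac{n-1}2}\lesssim\|\Pi_\mu\|_{2\to\infty}\lesssim\mu^{\frac nq}\|\Pi_\mu\|_{2\to q},$$
which settles $q\ge q_n$.

For $q\le q_n$ take $\Omega=\{r+|z|<1\}$, where $(r,\vartheta)$ are polar coordinates in $\mathbb R^2$ and $z\in\mathbb R^{n-2}$. Let $u$ be the lowest normalized eigenfunction with angular dependence $e^{\mathrm ik\vartheta}$, and let $\mu^2$ be its eigenvalue. A trial function at distance $\sim k^{-2/3}$ from the circle $\{r=1,\ z=0\}$ gives
$$k^2\int r^{-2}|u|^2\le\mu^2\le k^2+Ck^{4/3}.$$
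So half of the mass of $u$ lies in $\Omega\cap\{1-r\le C'k^{-2/3}\}$, a set of measure $O(k^{-2(n-1)/3})$. Hölder's inequality yields $\|u\|_q\gtrsim\mu^{\alpha(q)}$. $\square$

## 6. Proof of Theorem 4

Let $\mathfrak m$ be the measure with density $|u|^2+|\nabla u|^2$ on $\partial\Omega$ and $|\Delta u+u|(|u|+|\nabla u|)$ on $\Omega$. Let $E$ be its mass. We put
$$\rho_0=1_\Omega|u|^2,\qquad j_0=2\cdot1_\Omega\operatorname{Re}(\bar u\nabla u),\qquad S_0=1_\Omega\operatorname{Re}(\nabla u\otimes\nabla\bar u).$$
We write $\equiv$ for equality up to derivatives of bounded order of measures dominated by $C_n\mathfrak m$. By (2) and the divergence theorem,
$$\nabla\rho_0\equiv j_0,\qquad\tfrac12\operatorname{div}j_0\equiv\operatorname{tr}S_0-\rho_0,\qquad\operatorname{div}S_0\equiv\tfrac12\nabla(\operatorname{tr}S_0-\rho_0).\tag{6}$$
In these three relations the errors are undifferentiated measures. Consequently
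$$\operatorname{tr}S_0\equiv\rho_0+\tfrac12\Delta\rho_0,\qquad\operatorname{div}S_0\equiv\tfrac14\nabla\Delta\rho_0.\tag{7}$$

So condition (a) of Lemma 1 holds. Condition (b) follows by testing the second relation in (6) with the square of a cutoff and using $|j_0|^2\le4\rho_0\operatorname{tr}S_0$. Thus
$$\int_{B_r}(\rho_0+\operatorname{tr}S_0)\lesssim rE\qquad(r\ge1).\tag{8}$$
In particular we may assume $E>0$. We now extend $\rho_0,j_0,S_0,\mathfrak m$ periodically with period $\ell=4R$. Then (6) and (7) persist, and so does (8) for $r\le\ell$.

For small $\eta>0$ let $K_1$ be the probability density proportional to $e^{-\langle\eta x\rangle}$, and let $K=(1+\frac14\Delta)K_1$. Then $K\sim K_1$ and $|D^jK|+|D^jK_1|\le C_j\eta^jK$. Define
$$g=K*\mathfrak m,\qquad\rho=K*\rho_0,\qquad S=K*S_0+\eta^{-1}gI,\qquad F=\operatorname{tr}S.$$
Convolution with $K$ or $K_1$ turns every error in $\equiv$ into $O(g)$, uniformly in $\eta$.

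We verify (H3). Fix a unit vector $e$ and let $s=e\cdot Se$. Since $n\ge2$, we have $g\le\eta\min\{s,F-s\}$. From (7) we get
$$\rho\le(1+C\eta^2)F,\qquad\partial_e(F-\rho)=\tfrac12\partial_e\Delta\rho+O(g).\tag{9}$$
We also have $\partial_e\rho_0\equiv j_0\cdot e$ and $(j_0\cdot e)^2\le4\rho_0\,e\cdot S_0e$. The Cauchy–Schwarz inequality therefore gives
$$|\partial_e\rho|\le(2+C\eta)\sqrt{Fs},\qquad|\partial_e\Delta\rho|\le C\eta\sqrt{Fs}.\tag{10}$$

The bounds in terms of $F-s$ use the conservation law. Let $Y=(\operatorname{tr}S_0)e-S_0e$. Since $0\le S_0\le(\operatorname{tr}S_0)I$,
$$|Y|^2\le\operatorname{tr}S_0\,(\operatorname{tr}S_0-e\cdot S_0e).$$
By (7), $\operatorname{div}Y\equiv(1+\frac14\Delta)\partial_e\rho_0$. Convolving with $K_1$ and with $\Delta K_1$, we obtain
$$|\partial_e\rho|+|\partial_e\Delta\rho|\le C\eta\,K*|Y|+Cg\le C\eta\sqrt{F(F-s)}.\tag{11}$$
Now (9)–(11) give (H3) once $\eta=\eta(n)$ is fixed small enough.

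Finally, $\int_{\mathbb T}g=E$. So by (7) and (8), (H1) and (H2) hold after dividing $S$ and $\rho$ by $C_nE$, which does not affect (H3). Proposition 1 yields $\|F\|_{L^{q_n/2}(\mathbb T)}\lesssim R^\tau E$. Since $\int_Q\rho_0\lesssim\inf_Q\rho\lesssim\inf_QF$ for unit cubes $Q$, the theorem follows. $\square$

## 7. Proof of Proposition 1

Let $\sigma_k(M)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$, and let $\sigma=\sigma_{n-1}$. We call $M$ *admissible* if $\sigma_1(M),\dots,\sigma_{n-1}(M)>0$. A function is admissible if its Hessian is.

The following standard facts can be found in [21]. The admissible matrices form a convex cone on which $\sigma$ is elliptic and $\sigma^{1/(n-1)}$ is concave. Each of them has at least $n-1$ positive eigenvalues. The matrix field $\sigma'(D^2\phi)$ is divergence free. We also use three results for $n\ge3$.

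- **(F1)** [2] On a ball, the Dirichlet problem for $\sigma(D^2h)=f$ with smooth $f>0$ and smooth boundary values has a smooth admissible solution.
- **(F2)** [21, Section 5] An admissible $h$ that vanishes on $\partial B_r$ satisfies $\|h\|_\infty^{n-1}\le C_nr^{n-2}\int_{B_r}\sigma(D^2h)$. This follows from Wang's Hessian Sobolev inequality in the case $k=n-1>n/2$.
- **(F3)** [19], [21, Section 4] Let $h$ be admissible in $B_1(0)$. If $|h|\le1$ and $\|\sigma(D^2h)^{1/(n-1)}\|_{C^1}\le N$, then $|\nabla h(0)|\le C_{n,N}$. If $\sigma(D^2h)$ is constant, then $|\nabla h(0)|\le C_n\operatorname{osc}h$.

Define $\kappa>0$ by $n\kappa^{n-1}\ell^n=\int_{\mathbb T}F$. By (H2), $\int_{\mathbb T}F\lesssim\ell$ and $\kappa\lesssim\ell^{-1}$. Our multiplier is a smooth function $v$ on $\mathbb T$ such that
$$M:=\kappa I+D^2v\ \text{ is admissible},\qquad\sigma(M)=F.\tag{12}$$
For $n=2$ this is Poisson's equation. For $n\ge3$ we use the theorem of Dinew and Kołodziej [5]: on a compact Kähler manifold, the complex Hessian equation with a smooth positive right-hand side of the correct integral has a smooth admissible solution, unique up to constants. We apply it on $\mathbb T+\mathrm i\mathbb T$. By uniqueness the solution does not depend on the imaginary parts, which gives (12). See also [4] for real Hessian equations on compact manifolds.

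We first establish the pointwise inequalities. Put
$$G=M:S-\det M,\qquad A=\sum_{i,j}\sigma'(M)_{ij}\,\partial_iM:\partial_jM,\qquad B=\sum_{k,l}M_{kl}\,\sigma''(M)(\partial_kM,\partial_lM).$$
At a given point we use orthonormal coordinates in which $M=\operatorname{diag}(m_1,\dots,m_n)$ with $m_1\ge\dots\ge m_n$. We write $s_k=S_{kk}$ and $F_k=\partial_kF$.

**Lemma 2.** *We have $G\ge0$ and*

1. $A\ge F|\nabla M|^2/(2m_1)$,
2. $\sum_k|m_k|F_k^2/F\le(4+C\sqrt\delta)\,G$,
3. $|Z\cdot\nabla\Delta v|\le C\sqrt\delta\,(G+A)$,
4. $B\le\frac{n-2}{n-1}\sum_k|m_k|F_k^2/F+\frac34A$.

*Proof.* For $i<n$ let $t_i=1/m_i>0$, and put $P=\prod_{i<n}m_i$ and $T=\sum_{i<n}t_i$. Then $F=P(1+m_nT)$. In particular $m_nT>-1$, so $|m_n|\le m_{n-1}$.

The matrix $\sigma'(M)$ is diagonal, with entries $a_i$ given by
$$m_ia_i=F-Pm_nt_i\quad(i<n),\qquad a_n=PT.$$
If $m_n>0$, then $F\ge P(1+m_nt_i)\ge2Pm_nt_i$. Moreover $m_{n-1}a_n\ge\max\{P,Pm_nT\}$. So in all cases
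$$F\le2m_ia_i\quad(i<n),\qquad F\le2m_{n-1}a_n.\tag{13}$$
Since $A=\sum_ia_i|\partial_iM|^2$, this proves 1.

Because $\operatorname{tr}S=F$ and $m_nF-\det M=m_n^2a_n$, we have the identity
$$G=\sum_{k<n}(m_k-m_n)s_k+m_n^2a_n\ge0.\tag{14}$$
It implies
$$m_{n-1}(F-s_n)\le\sum_{k<n}m_ks_k\le3G.\tag{15}$$
Indeed, this is clear if $m_n\le m_{n-1}/2$. Otherwise $m_nT\ge\frac12$, so $m_nF\le3m_n^2a_n$, and (15) follows again.

By (H3), $|\nabla F|^2/F\le\min\{\delta F,\ 5(F-s_n)\}$. Together with (13)–(15) this gives
$$\Big(\frac{m_n|\nabla F|^2}F\Big)^2\le5\delta\,m_n^2F(F-s_n)\le10\delta\,(m_n^2a_n)\,m_{n-1}(F-s_n)\le30\,\delta G^2 .$$
Also $\sum_{k<n}(m_k-m_n)F_k^2/F\le(4+\delta)G$. These two bounds prove 2.

From (H3), (13) and (15) we get
$$\sum_i\frac{Z_i^2}{a_i}\le2\delta\sum_{i<n}m_is_i+2\delta\,m_{n-1}(F-s_n)\le12\,\delta G .$$
Since $|\partial_i\Delta v|\le\sqrt n\,|\partial_iM|$, the Cauchy–Schwarz inequality proves 3.

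It remains to prove 4. For $n=2$ we have $B=0$, so let $n\ge3$. The concavity of $\sigma^{1/(n-1)}$ gives
$$\sigma''(M)(\partial_kM,\partial_kM)\le\frac{n-2}{n-1}\frac{F_k^2}F .$$
This handles all terms of $B$ with $m_k\ge0$. So it suffices to show, for $m_n<0$ and all symmetric $\xi$, that
$$|m_n|\,|\sigma''(M)(\xi,\xi)|\le\tfrac34a_n|\xi|^2.\tag{16}$$
We have $\sigma''(M)(\xi,\xi)=\sum_{i\ne j}c_{ij}(\xi_{ii}\xi_{jj}-\xi_{ij}^2)$, where for distinct $i,j<n$
$$c_{ij}=Pt_it_j\big(1+m_n(T-t_i-t_j)\big),\qquad c_{in}=c_{ni}=Pt_i(T-t_i).$$
Put $\theta_i=t_i/T$ and $b_{ij}=|m_n|c_{ij}/a_n$. Since $|m_n|T<1$ and $\sum\theta_i=1$,
$$0\le b_{ij}\le\theta_i\theta_j\le\tfrac14,\qquad0\le b_{in}\le\theta_i(1-\theta_i)\le\tfrac14 .$$
So the off-diagonal entries of $\xi$ contribute at most $\frac14a_n\sum_{i\ne j}\xi_{ij}^2$ to (16).

For the diagonal entries consider the matrix $(b_{ij})$ with zeros on the diagonal. Its block $i,j<n$ has row sums at most $\frac14$. Its last column satisfies $\sum_ib_{in}^2\le\frac14\sum_i\theta_i=\frac14$. Its operator norm is therefore at most $\frac14+\frac12$. This proves (16). $\square$

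Next we bound the gradient of the multiplier.

**Lemma 3.** *For every $N\in\mathbb N$ we have $\|\nabla v\|_\infty\le C_{n,N}\,\ell^{1/N}$.*

*Proof.* By (H3), $|\nabla F|\le F$, and so $F\lesssim1$ by (H2). For $n=2$, Green's function of the torus and (H2) give $|\nabla v|\lesssim1+\log\ell$.

Let $n\ge3$ and fix $x_0$. All balls below are centred at $x_0$. Put $\phi=v+\frac\kappa2|x-x_0|^2$ and
$$\omega(r)=\operatorname{osc}_{B_r}\phi,\qquad d(r)=\Big(r^{n-2}\int_{B_r}F\Big)^{\frac1{n-1}}.$$
By (F1) there are admissible functions $h,\psi$ on $B_r$ with
$$\sigma(D^2h)=\min F,\quad h|_{\partial B_r}=\phi,\qquad\sigma(D^2\psi)=F,\quad\psi|_{\partial B_r}=0.$$
The function $\sigma^{1/(n-1)}$ is superadditive, so the comparison principle gives $h+\psi\le\phi\le h$. By (F2), $|\phi-h|\lesssim d(r)$. Applying (F3) to $h$ at the points of $B_{r/2}$, we obtain
$$\omega(\theta r)\le C\theta\,\omega(r)+Cd(r)\qquad(0<\theta\le\tfrac12).\tag{17}$$

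First fix $\theta\le\frac12$ with $C\theta\le\frac12$ and take $r=\sqrt n\,\ell/\theta$. Then $d(r)+\kappa r^2\lesssim\ell$, and $B_{\theta r}$ contains a period cell. So (17) gives $\operatorname{osc}v\le\frac12\operatorname{osc}v+C\ell$, whence $\omega(\ell)\lesssim\ell$.

If $\ell\ge2^N$, we now apply (17) $N$ times with $\theta=\ell^{-1/N}$, starting from $r=\ell$. By (H2), $d(r)\le r$, so each step reads
$$\frac{\omega(\theta r)}{\theta r}\le C\,\frac{\omega(r)}r+C\ell^{1/N}.$$
Hence $\omega(1)\le C_N\ell^{1/N}$. For $\ell<2^N$ this bound is immediate. Finally, (F3) applied to $(\phi-\phi(x_0))/(1+\omega(1))$ gives $|\nabla v(x_0)|\lesssim1+\omega(1)$. $\square$

**Proof of Proposition 1.** All integrals are over $\mathbb T$, and $L:=1+\|\nabla v\|_\infty$. Testing (H1) with $\nabla v$ and using $\kappa\int F\lesssim1$, we get
$$\int M:S\le\frac14\int\Delta v\,\Delta\rho+CL=\frac14\int\Delta v\,\Delta F-\frac14\int Z\cdot\nabla\Delta v+CL .$$
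We differentiate (12) twice. Since $\partial_{kl}M_{ij}=\partial_{ij}M_{kl}$ and $\sigma'(M)$ is divergence free,
$$\int\Delta v\,\Delta F=\int M:D^2F=\int\sum_{i,j}\sigma'(M)_{ij}\,M:\partial_{ij}M+\int B=\int(B-A).$$
The determinant is a null Lagrangian, so $\int\det M=\kappa^n\ell^n>0$. Altogether,
$$\int\Big(G+\tfrac14A-\tfrac14B+\tfrac14Z\cdot\nabla\Delta v\Big)\le CL .$$
By Lemma 2 the integrand is at least $\big(\frac1{n-1}-C\sqrt\delta\big)G+\big(\frac1{16}-C\sqrt\delta\big)A$. We fix $\delta=\delta(n)$ small and conclude that
$$\int(G+A)\lesssim L.\tag{18}$$

Let $n\ge3$ and $Y=\int Fm_1^3$. Since $|m_n|\le m_{n-1}$, we have $m_1^3\le\operatorname{tr}M^3$. Hence
$$Y\le\int FM^2:M=\kappa\int F|M|^2-\int\nabla v\cdot\operatorname{div}(FM^2).$$
By Hölder's inequality the first term is $O(Y^{2/3})$. For the second, parts 1 and 2 of Lemma 2 give
$$|\operatorname{div}(FM^2)|\lesssim\sum_km_k^2|F_k|+Fm_1|\nabla M|\lesssim(Fm_1^3)^{1/2}(G+A)^{1/2}.$$
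With (18) we obtain
$$Y\lesssim Y^{2/3}+L^{3/2}Y^{1/2},\tag{19}$$
so $Y\lesssim L^3$. Since $F\le nm_1^{n-1}$, it follows that $\int F^{1+\frac3{n-1}}\lesssim L^3$.

For $n=2$ we have $F=2\kappa+\Delta v$ and $|\nabla F|^2\le2A$. Then
$$Y:=\int F^4=2\kappa\int F^3-3\int F^2\nabla F\cdot\nabla v$$
also satisfies (19). In both cases Lemma 3 finishes the proof. $\square$

## 8. Proof of Proposition 2

Let $\Gamma$ be the graph of $\gamma$, and let $\Omega_1,\Omega_2$ be the regions above and below it. We will apply Theorem 4 on each side. The trace of $u$ is controlled by a Rellich identity. For the trace of $\nabla u$ we also need the following lemma, in which the balls have a common centre on $\Gamma$.

**Lemma 4.** *For every $\eta>0$ there is $C_\eta$, depending also on $n$ and on bounds for $\|W\|_\infty$ and $\|\nabla\gamma\|_\infty$, such that all $w\in H^2(B_4)$ satisfy*
$$\|w\|_{L^2(B_2)}\le\eta\|w\|_{L^2(B_4)}+C_\eta\Big(\big\||w|+|\nabla w|\big\|_{L^2(\Gamma\cap B_4)}+\|\Delta w+Ww\|_{L^2(B_4)}\Big).$$

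*Proof.* Otherwise there are $w_j,\gamma_j,W^{(j)}$ such that $\|w_j\|_{L^2(B_2)}=1$, $\|w_j\|_{L^2(B_4)}\le1/\eta$, and the bracket tends to $0$. By interior regularity $(w_j)$ is bounded in $H^2(B_3)$. Along a subsequence, $w_j\to w$ in $L^2(B_3)$, $\gamma_j\to\gamma$ locally uniformly, and $W^{(j)}\to W$ weakly-$*$.

By Green's formula, $(\Delta+W^{(j)})(1_{\{y>\gamma_j\}}w_j)\to0$ in distributions on $B_3$. So $1_{\{y>\gamma\}}w$ is annihilated by $\Delta+W$ and vanishes on an open set. By unique continuation it is zero. The same holds below the graph, which contradicts $\|w\|_{L^2(B_2)}=1$. $\square$

**Proof of Proposition 2.** By homogeneity we may assume $E\le1$.

*Step 1: the trace of $u$ and localization.* Testing the equation with $\partial_y\bar u$ gives
$$(W_2-W_1)\int|u(x',\gamma(x'))|^2\,dx'=2\operatorname{Re}\int f\,\partial_y\bar u .$$
Thus $\|u\|_{L^2(\Gamma)}\lesssim1$. By (3), condition (a) of Lemma 1 holds.

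Every unit ball contains a ball of fixed radius on which $W$ is a nonzero constant. Testing the equation with a bump function there controls a mean value of $u$. Poincaré's inequality then gives
$$\|u\|_{L^2(B_1)}\lesssim\|\nabla u\|_{L^2(B_1)}+\|f\|_{L^2(B_1)},$$
which implies condition (b). So $\int_{B_r}(|u|^2+|\nabla u|^2)\lesssim r$ for $r\ge1$.

Let $w=\chi u$, where $\chi$ is a standard cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. With $g=\Delta w+Ww$ we obtain
$$\|w\|_{L^2(\Gamma)}+\int|g|\big(|g|+|w|+|\nabla w|\big)\lesssim1,\qquad\|w\|_2^2\lesssim R.\tag{20}$$

*Step 2: the trace of $\nabla w$.* Put $D=\|\nabla w\|_{L^2(\Gamma)}$. For $0<h\le1$ let
$$\beta(h)=h^{-3/2}\|w\|_{L^2(\{\operatorname{dist}(\cdot,\Gamma)<h\})}.$$
Denote by $w_0,a,b$ the traces of $w,\nabla_{x'}w,\partial_yw$ as functions of $x'$, so that $\nabla w_0=a+b\nabla\gamma$. In $\Omega_1$ we have
$$\operatorname{div}\Big(2\operatorname{Re}(\partial_y\bar w\,\nabla w)-(|\nabla w|^2-W_1|w|^2)e_n\Big)=2\operatorname{Re}(g\,\partial_y\bar w).$$
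We integrate over $\Omega_1$ and substitute $b\nabla\gamma=\nabla w_0-a$. This gives
$$\int\Big(2\operatorname{Re}(a\cdot\nabla\bar w_0)-|a|^2-|b|^2-W_1|w_0|^2\Big)dx'=O(1).$$
Hence $D^2\lesssim1+\|w_0\|_{\dot H^{1/2}}\|a\|_{\dot H^{1/2}}$.

By interpolation, $\|w_0\|_{\dot H^{1/2}}\lesssim D^{1/2}$. To estimate $a$, we cut $\nabla w$ off at distance $h/2$ from $\Gamma$ and use the trace theorem and interior $H^2$-estimates. This gives $\|a\|_{\dot H^{1/2}}\lesssim1+h^{-1/2}\beta(h)$. So $D\lesssim1+h^{-1/3}\beta(h)^{2/3}$, and Young's inequality yields
$$D\le\eta'\beta(h)+C_{\eta'}h^{-1}\qquad\text{for every }\eta'>0.\tag{21}$$

Next we rescale Lemma 4 by $h\le\frac14$ and sum its square over a maximal $h$-separated subset of $\Gamma$. By (20),
$$\beta(h)\le C\eta\,\beta(4h)+C_\eta(h^{-1}+D).$$
Let $N\in\mathbb N$. We insert (21) and choose first $\eta$ and then $\eta'$ small. The result is
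$$\beta(h)\le4^{-N}\beta(4h)+C_Nh^{-1}.$$
Since $\beta(1)\lesssim R^{1/2}$, iteration gives $\beta(h)\lesssim h^NR^{1/2}+h^{-1}$ for $h=4^{-j}$. Taking $h\sim R^{-1/N}$ in (21), we arrive at $D\lesssim R^{1/N}$.

*Step 3: conclusion.* If $W_j>0$, we rescale by $\sqrt{W_j}$ and apply Theorem 4 on $\Omega_j$. With (20) and Step 2 this gives
$$\|1_{\Omega_j}w\|_{X^{q_n}}^2\lesssim R^{1/N}(1+D^2)\lesssim R^{3/N}.$$
If $W_j<0$, testing the equation on $\Omega_j$ with $\bar w$ gives $\|1_{\Omega_j}w\|_2^2\lesssim1+D$, and $L^2\subset X^{q_n}$. Since $N$ is arbitrary, the proposition follows. $\square$
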